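\documentclass[12pt,a4paper,tightenlines,eqsecnum,nofootinbib]{revtex4}
\usepackage{amsmath,amssymb}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\d{\mathrm{d}}
\def\eps{\varepsilon}
\def\R{\mathbb{R}}
\def\IM{\mathop{\rm Im}\nolimits}
\def\RE{\mathop{\rm Re}\nolimits}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\begin{document}
\title{Low-energy scattering of many particles in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
It is shown that the low-energy dynamics of any number of particles in the plane depends on the forces only through the two-body scattering length. The potentials may be non-central and of either sign, may have deeply bound states, and may include three-body forces. The error is a positive power of the momentum, outside a set of coupling constants whose measure is equally small. As a consequence, for almost every coupling, the $N$-body scattering amplitude is universal to all orders in $1/\ln k$, and the two-dimensional Gross--Pitaevskii equation holds without any assumption of repulsion or stability. For almost every large scattering length, the zero-range model is obtained for every $N$.
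\end{abstract}
\maketitle

\section{Introduction}
For two particles in two dimensions (2D), low-energy scattering is universal \cite{CKMW,KMSW}. Khuri, Martin, Richard and Wu \cite{KMRW} gave conditions on a central potential under which the S-wave phase-shift obeys
\be\label{cot}
\cot\delta_0(k)=\frac2\pi\left[\ln\frac{ka}2+\gamma_E\right]+o(1)~,
\ee
where $\gamma_E$ is Euler's constant and the scattering length $a$ is the zero of the asymptotic zero-energy wave function. If the potential falls off as $r^{-\nu}$ with $\nu>2$, the remainder is bounded by a power of $k$. Thus every order in $1/\ln k$ is fixed by $a$, whatever the sign of the potential and the number of its bound states.

The usefulness of the scattering length rests on the belief that the same is true for more than two particles. This is why one replaces the force between atoms by a soft repulsion in the theory of the dilute gas, or by a contact interaction in the study of few-body states \cite{BT,HS}.

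As far as we know, this replacement has been justified only for special potentials. The 2D Gross--Pitaevskii theory was derived for $V\ge0$, by Lieb, Seiringer and Yngvason for the ground state \cite{LSY} and by Jeblick, Leopold and Pickl for the time evolution \cite{JLP}. In three dimensions (3D), a small negative part has been allowed \cite{JP}. The $N$-body contact interaction of Dell'Antonio, Figari and Teta \cite{DFT} was obtained as a limit of potentials whose strength tends to zero \cite{GQT,GH}.

The potential between two alkali atoms is of neither kind, since it binds many molecular levels. The gas is then only metastable: three atoms may recombine into a molecule and a fast atom. The energy of the gas lies deep inside the continuous spectrum, and its conservation gives no control on the wave function.

In this paper we prove universality in 2D for such potentials, and for any number of particles. The place of the energy estimate is taken by an average over the coupling constant. This works because, after a change of the unit of time, decreasing the coupling amounts to adding kinetic energy, which is a positive perturbation whatever the sign of the potential. Spectral averaging is familiar from the theory of random operators \cite{SW,CH}. We combine it with a pair-correlation factor of Jastrow type \cite{Jastrow}.

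The result is stated in Sec.~\ref{se:res}. Section~\ref{se:weak} deals with a weak square potential, which serves as the standard of comparison. In Sec.~\ref{se:gen}, its wave functions are turned into approximate solutions for a general potential, and in Sec.~\ref{se:av} the proof is completed by averaging. Section~\ref{se:app} gives the applications to $N$-body scattering, to the dilute gas and to large scattering lengths.

\section{The scattering length and the main result}\label{se:res}
We take $N\ge2$ particles of unit mass. For a pair $\alpha=\{i<j\}$ we write $x_\alpha=x_i-x_j$. The pair potential $V\neq0$ and the three-body potential $W$ are real and satisfy, for some $\nu>2$,
\be\label{decay}
|V(x)|\le C(1+|x|)^{-\nu}~,\qquad |W(y,y')|\le C(1+|y|+|y'|)^{-\nu}~.
\ee
We put $\eta=\min(\nu-2,1)/3$. Lengths are measured in units of the wavelength, so that low energy means a small range $\eps$. With $V_\eps=\eps^{-2}V(\cdot/\eps)$ and $W_\eps=\eps^{-2}W(\cdot/\eps)$, the Hamiltonian on $L^2(\R^{2N})$ is
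\be\label{H}
H_g=H_0+g\sum_\alpha V_\eps(x_\alpha)+g\sum_{i<j<l}W_\eps(x_i-x_l,x_j-x_l)~,\qquad H_0=-\frac12\sum_i\Delta_i~.
\ee
No symmetry of the wave function is needed. If the potentials are invariant under permutations, the results apply to bosons and to fermions by restriction.

In Appendix~\ref{app:a} we check the following standard facts. There is a discrete set $Z\subset\R$, containing $0$, such that for $g\notin Z$ the equation $(-\Delta+gV)f_g=0$ on $\R^2$ has a solution with
\be\label{fg}
\begin{aligned}
\left|f_g-\ln\frac{|x|}{a(g)}\right|+|x|\,\bigl|\nabla(f_g-\ln|x|)\bigr|&\le D(g)\,|x|^{-\eta}&&(|x|\ge1)~,\\
|f_g|+|\nabla f_g|&\le D(g)&&(|x|\le1)~.
\end{aligned}
\ee
This defines the scattering length $a(g)>0$, as in Ref.~\cite{KMRW}. The function $\ln a(g)$ is meromorphic. On bounded sets of couplings, $D$, $\ln a$ and $\d\ln a/\d g$ grow at most as an inverse power of ${\rm dist}(g,Z)$. If $V\ge0$, then $Z$ has no positive element. The scattering length of $gV_\eps$ is $\eps a(g)$.

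Let $L=\ln(1/\eps)$ and $\ell=\eps^{1/2}$. The standard of comparison is
\be\label{U}
\tilde H_g=H_0+\sum_\alpha U(x_\alpha)~,\qquad U(x)=2\gamma\,\ell^{-2}\,{\bf 1}(|x|<\ell)~,
\ee
where the small number $\gamma$ is chosen so that $U$ also has scattering length $\eps a(g)$. With $z=\sqrt{2\gamma}$, this condition reads
\be\label{gamma}
\ln\frac{\ell}{\eps a}=\frac{I_0(z)}{z\,I_1(z)}=\frac1\gamma+\frac14+O(\gamma)~.
\ee
When the left-hand side is large in modulus, Eq.~(\ref{gamma}) defines $\gamma$ as an analytic function of its reciprocal. Thus $\tilde H_g$ depends on $V$, $W$ and $g$ only through $a(g)$.

\begin{theorem}\label{th}
For each $\nu>2$ there is a number $\sigma\in(0,\eta]$ with the following property. Let $V$, $W$ and $M$ be given, and let $\eps$ be small enough. Consider one of the two cases
\begin{center}
{\rm(i)} $a(g)\le\eps^{-1/4}$ and $N\le\eps^{-\sigma}$;\qquad {\rm(ii)} $\eps a(g)\ge\eps^\sigma$ and $N\le M$.
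\end{center}
Let ${\cal G}$ be the set of couplings which belong to this case and satisfy $|g|\le M$ and ${\rm dist}(g,Z)\ge L^{-2}$. For any $\psi_0$ with $\|\psi_0\|=1$ and $\|\nabla\psi_0\|\le\eps^{-\sigma}$, put
\be
e(g)=\sup_{|t|\le\eps^{-\sigma}}\bigl\|e^{-itH_g}\psi_0-e^{-it\tilde H_g}\psi_0\bigr\|~.
\ee
Then
\be\label{main}
\int_{\cal G}e(g)^2\,\d g\le\eps^{3\sigma}~.
\ee
In particular, $e(g)\le\eps^\sigma$ outside a subset of ${\cal G}$ of measure at most $\eps^\sigma$. If $V\ge0$ and $W\ge0$, then in case {\rm(i)} one has $e(g)\le\eps^\sigma$ for every positive $g\in{\cal G}$.
\end{theorem}

Case (i) contains any fixed potential $gV$ with $g\notin Z$, at low energy. Here $U$ is a barrier and $\tilde H_g\ge0$, so that the state stays close to that of a system in which no molecule can form. The number of particles may be a power of $1/\eps$. Case (ii) is the resonant case, in which the scattering length is comparable to the wavelength and $U$ is a shallow well. The exceptional set may depend on $\psi_0$. We shall see in Sec.~\ref{se:app} that exceptional couplings do occur.

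\section{The weak coupling case}\label{se:weak}
Throughout the proof, $\sigma\le1/32$ is a small number to be fixed at the end, and
\be
\Lambda=\eps^{-\sigma}~,\qquad b=\eps^{1/16}~,\qquad s=\sqrt{\sigma/6}~,\qquad w=b^s~.
\ee
We write $X\lesssim Y$ if $X\le\Lambda^CY$ for small $\eps$, where $C$ is an \emph{absolute} constant. This notation absorbs fixed powers of $N$ and of the time, as well as all constants and all powers of $L$. In particular it absorbs $D(g)$, $\ln a(g)$ and $\d\ln a/\d g$ for $g\in{\cal G}$. We shall gain a power of $w$. Its exponent is proportional to $\sqrt\sigma$, and it therefore beats $\Lambda^C$ when $\sigma$ is small.

In this section and the next, $g\in{\cal G}$ is fixed and $\tilde H=\tilde H_g$.

\subsection*{Two inequalities}
For $\omega\ge0$ on $\R^2$,
\be\label{log}
\int\omega|u|^2\le C L\,\bigl(\|\omega\|_1+\eps^2\|\omega\|_\infty\bigr)\,\|u\|_{H^1}^2~.
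\ee
This follows from H\"older's inequality and the Sobolev inequality $\|u\|_{2p}^2\le Cp\|u\|_{H^1}^2$, with $p=L$. We use it on $\R^{2N}$ in a variable $x_\alpha$, keeping fixed the center of mass of the pair and the other particles. Derivatives with respect to $x_\alpha$ are meant in the same sense.

For two different pairs, let $\rho=\rho_{\alpha\beta}=(|x_\alpha|^2+|x_\beta|^2)^{1/2}$. The linear map $x\mapsto(x_\alpha,x_\beta)$ is onto $\R^4$, and its singular values lie in $[1,\sqrt3]$. Hardy's inequality in four dimensions then gives
\be\label{hardy}
\|u/\rho\|\le\|\nabla u\|~,\qquad |\nabla\rho|^2\le3~.
\ee

\subsection*{Properties of the square potential}
In both cases $|\ln(\ell/\eps a)|\ge L/4$, so $|\gamma|\le C/L$. Moreover,
\be\label{G}
G:=\tilde H+\Lambda^4+1\ge\sigma H_0+1~.
\ee
This is obvious in case (i). For case (ii) it is proved in Appendix~\ref{app:b}. Together with (\ref{log}), it gives
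\be\label{equiv}
\|\psi\|_{H^1}^2\lesssim\langle\psi,G\psi\rangle\lesssim\|\psi\|_{H^1}^2~.
\ee
For two particles, it shows that $h=-\Delta_x+U(x)\ge-\Lambda^4$.

Let $\tilde F$ be the zero-energy solution of $h$ which equals $\ln(r/\eps a)$ for $r=|x|\ge\ell$. For $r<\ell$ it equals $\ln(\ell/\eps a)\,I_0(zr/\ell)/I_0(z)$. Hence, for $r\le b$,
\be\label{Ft}
L/32\le|\tilde F|\lesssim1~,\qquad|\nabla\tilde F|\le C/\max(r,\ell)~.
\ee

The first lemma says that two pairs are seldom close at the same time. Its proof uses a weight in the manner of Agmon \cite{Agmon}.

\begin{lemma}\label{l1}
For $\psi\in H^2(\R^{2N})$ and $\rho=\rho_{\alpha\beta}$, one has $\|\rho^{-s}\nabla\psi\|+\|\rho^{-1-s}\psi\|\lesssim\|G\psi\|$.
\end{lemma}

\noindent\emph{Proof.} Let $m=(\rho^2+\kappa^2)^{-s/2}$ with $\kappa>0$. Then $|\nabla m|\le\sqrt3\,s\,m/\rho$. By (\ref{G}) and (\ref{hardy}),
\be
\RE\langle m^2\psi,G\psi\rangle=\langle m\psi,Gm\psi\rangle-\tfrac12\|\psi\nabla m\|^2
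\ge\frac{\sigma-3s^2}2\,\|\nabla(m\psi)\|^2=\frac\sigma4\,\|\nabla(m\psi)\|^2~.
\ee
Since $m^2\le1+1/\rho$, the left-hand side is $\lesssim\|G\psi\|^2$. By (\ref{hardy}), $\|\nabla(m\psi)\|$ controls both $\|m\psi/\rho\|$ and $\|m\nabla\psi\|$. Now let $\kappa\to0$. \hfill$\square$

\medskip
Fix a smooth function $\theta$ with values in $[0,1]$, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Define
\be
\Theta=\prod_{\{\alpha,\beta\},\ \alpha\ne\beta}\theta(\rho_{\alpha\beta}/b)~,\qquad\phi=\Theta\psi~.
\ee
On the support of $\Theta$, at most one pair has $|x_\alpha|\le b/2$. The function $1-\Theta$ vanishes unless some $\rho_{\alpha\beta}\le2b$, and
\be\label{dTheta}
|\nabla\Theta|\lesssim\sum_{\alpha\ne\beta}\frac{{\bf 1}(\rho_{\alpha\beta}\le2b)}b~,\qquad
|\Delta\Theta|\lesssim\sum_{\alpha\ne\beta}\frac{{\bf 1}(\rho_{\alpha\beta}\le2b)}{b^2}~.
\ee
Thus (\ref{hardy}) gives
\be\label{phi}
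\|\phi\|_{H^1}\lesssim\|\psi\|_{H^1}~,\qquad\|\phi-\psi\|\lesssim b\,\|\psi\|_{H^1}~.
\ee

The second lemma says that, near an isolated collision, $\phi$ is almost proportional to $\tilde F$. The idea of gaining regularity by dividing by the zero-energy solution was used in 3D by Erd\H os, Schlein and Yau \cite{ESY}.

\begin{lemma}\label{l2}
For $\psi\in H^2(\R^{2N})$ and every pair $\alpha$,
\be
\bigl\|{\bf 1}(|x_\alpha|\le2\ell)\,\nabla_{x_\alpha}\bigl(\phi/\tilde F(x_\alpha)\bigr)\bigr\|\lesssim\eps^{1/8}\|G\psi\|~.
\ee
\end{lemma}

\noindent\emph{Proof.} Write $x=x_\alpha$ and $r=|x|$, and let $\phi_\alpha=[1-\theta(4r/b)]\,\phi$. Commuting $G$ with the cutoffs gives $\|G\phi_\alpha\|\lesssim b^{-2}\|G\psi\|$.

On the support of $\phi_\alpha$, the potentials of all the other pairs vanish. So $G$ acts there as the sum of $h+\Lambda^4+1$ and the kinetic energy of the remaining variables. These two operators are non-negative and commute. Therefore
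\be
\|h\phi_\alpha\|\lesssim b^{-2}\|G\psi\|~.
\ee

Let $u=\phi_\alpha/\tilde F$, considered as a function of $x$ supported in $r\le b/2$. We have $h\phi_\alpha=-\tilde F\Delta u-2\nabla\tilde F\cdot\nabla u$. By (\ref{Ft}),
\be\label{du}
|\Delta u|\le|h\phi_\alpha|+\frac C{Lr}\,|\nabla u|~.
\ee
On the other hand, $|\nabla u|\le(2\pi|x|)^{-1}*|\Delta u|$. The kernel $|x|^{-1/2}|x-y|^{-1}|y|^{-1/2}$ defines a bounded operator on $L^2(\R^2)$, by Schur's test with the function $|y|^{-1}$. Hence
\be
\|r^{-1/2}\nabla u\|\le C\|r^{1/2}\Delta u\|~,
\ee
and the left-hand side is finite because $u\in H^2$. For large $L$, the last term of (\ref{du}) is absorbed, and we obtain $\|r^{-1/2}\nabla u\|\le C\|h\phi_\alpha\|$. Restricting to $r\le2\ell$ gains a factor $(2\ell)^{1/2}$, and $\ell^{1/2}b^{-2}=\eps^{1/8}$. \hfill$\square$

\section{The case of a general potential}\label{se:gen}
We now replace $\tilde F$, at short distance, by the true zero-energy solution $F(x)=f_g(x/\eps)$. Let $\chi(x)=1-\theta(|x|/\ell)$, and define
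\be
j=1+\chi\,\bigl(F/\tilde F-1\bigr)~,\qquad J=1+\sum_\alpha\,[\,j(x_\alpha)-1\,]~,\qquad{\cal J}\psi=J\,\Theta\,\psi~.
\ee
Here $j=1$ for $r\ge2\ell$. We divide only by $\tilde F$, so the nodes of $F$, which reflect the deep bound states, cause no difficulty. By (\ref{fg}) and (\ref{Ft}),
\be\label{j}
|j|\lesssim1~,\qquad|\nabla j|\lesssim\frac{{\bf 1}(r\le2\ell)}{\eps+r}~.
\ee
For fixed $\eps$, the function $\Delta j$ is bounded, so ${\cal J}$ is a bounded operator on $H^2$.

Let $K=H_0+1$ and $\|v\|_{-1}=\|K^{-1/2}v\|$. We take $\sigma$ so small that $s/16\le\min(\eta/2,1/8)$.

\begin{lemma}\label{l3}
For $\psi\in H^2(\R^{2N})$,
\be\label{J1}
\|{\cal J}\psi-\psi\|\lesssim b\,\|\psi\|_{H^1}~,\qquad\|{\cal J}\psi\|_{H^1}\lesssim\|\psi\|_{H^1}~,
\ee
and
\be\label{J2}
\bigl\|(H_g{\cal J}-{\cal J}\tilde H)\psi\bigr\|_{-1}\lesssim w\,\|G\psi\|~.
\ee
\end{lemma}

\noindent\emph{Proof.} The bounds (\ref{J1}) follow from (\ref{phi}) and (\ref{j}), by using (\ref{log}) with $\omega={\bf 1}(r\le2\ell)$ and with $\omega=|\nabla j|^2$.

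For (\ref{J2}), we write
\be\label{split}
(H_g{\cal J}-{\cal J}\tilde H)\psi=J\,[H_0,\Theta]\psi+(H_gJ-J\tilde H)\phi
\ee
and take the scalar product with a function $\xi\in H^1$. By (\ref{dTheta}), (\ref{hardy}) and Lemma~\ref{l1}, the first term contributes
\be
\lesssim\sum_{\alpha\ne\beta}\|\xi/\rho_{\alpha\beta}\|\;b^s\bigl(\|\rho_{\alpha\beta}^{-s}\nabla\psi\|+\|\rho_{\alpha\beta}^{-1-s}\psi\|\bigr)\lesssim w\,\|\xi\|_{H^1}\|G\psi\|~.
\ee

For the second term, consider first a single pair in the region $r\le2\ell$. There $j\tilde F=\chi F+(1-\chi)\tilde F$, and
\be
q:=(-\Delta+gV_\eps)(j\tilde F)=[-\Delta,\chi](F-\tilde F)+(1-\chi)\,gV_\eps\tilde F~.
\ee
The function $q$ vanishes for $r<\ell$. For $\ell\le r\le2\ell$, Eqs.~(\ref{decay}) and (\ref{fg}) give $|q|\lesssim(\eps/\ell)^\eta\ell^{-2}$. Using $h\tilde F=0$, a direct computation yields
\be\label{id}
(-\Delta_x+gV_\eps)(j\phi)-j\,h\phi=\frac q{\tilde F}\,\phi-2\tilde F\,\nabla j\cdot\nabla_x\frac\phi{\tilde F}~.
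\ee

On the support of $\Theta$, at most one pair has $|x_\alpha|\le2\ell$, and for that pair $J=j(x_\alpha)$. Consequently
\be\label{two}
(H_gJ-J\tilde H)\phi=-2\sum_\alpha(\tilde F\nabla j)(x_\alpha)\cdot\nabla_{x_\alpha}\frac\phi{\tilde F(x_\alpha)}+Y\phi~.
\ee
The function $Y$ collects the terms $q/\tilde F$, the tails $gJV_\eps(x_\beta)$ with $|x_\beta|>2\ell$, and the three-body terms $gJW_\eps$. For the tails we have $|V_\eps|\le C\eps^\eta r^{-2-\eta}$. For the three-body terms we have $|W_\eps|\le C\eps^\eta\rho^{-2-\eta}$, with $\rho\ge b$ on the support of $\Theta$. Hence, on this support,
\be
|Y|\lesssim\eps^{\eta/2}\Bigl[\sum_\alpha\frac{\ell^\eta}{(\ell+|x_\alpha|)^{2+\eta}}+\sum_{\alpha\ne\beta}\rho_{\alpha\beta}^{-2}\Bigr]~.
\ee
By (\ref{log}) and (\ref{hardy}), $|\langle\xi,Y\phi\rangle|\lesssim\eps^{\eta/2}\|\xi\|_{H^1}\|\phi\|_{H^1}$.

Finally, $\|\xi\,\nabla j(x_\alpha)\|\lesssim\|\xi\|_{H^1}$ by (\ref{log}). So Lemma~\ref{l2} shows that the sum in (\ref{two}) contributes $\lesssim\eps^{1/8}\|\xi\|_{H^1}\|G\psi\|$. Both $\eps^{\eta/2}$ and $\eps^{1/8}$ are at most $w$. \hfill$\square$

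\section{The average over the coupling constant}\label{se:av}
The error in Lemma~\ref{l3} is small in the norm $\|\cdot\|_{-1}$, but not in $L^2$. If the kinetic energy of the true solution were under control, this would suffice. In the presence of deep bound states it is not. The next lemma shows that the error is nevertheless harmless for most couplings. Its first step is the usual spectral averaging \cite{SW,CH}.

\begin{lemma}\label{l4}
Let $H$ be the sum of $H_0$ and a bounded real potential, and let $A_\tau=H+\tau K$. For any continuous function $T:[0,t]\to L^2$,
\be\label{avt}
\int_0^\infty\d\tau\,\Bigl\|\int_0^te^{-i(t-t')A_\tau}\,T(t')\,\d t'\Bigr\|^2\le2\pi\int_0^t\|T(t')\|_{-1}^2\,\d t'~.
\ee
\end{lemma}

\noindent\emph{Proof.} Let $\zeta=E+iy$ with $y>0$, and let $v\in L^2$. The operator $B=K^{-1/2}(H-\zeta)K^{-1/2}$ is bounded, and $\IM B=-yK^{-1}\le0$. Hence
\be
m(\tau)=\bigl\langle K^{-1/2}v,\,(B+\tau)^{-1}K^{-1/2}v\bigr\rangle
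\ee
is analytic for $\IM\tau<0$. It has $\IM m\ge0$ there, and $\tau m(\tau)\to\|v\|_{-1}^2$ at infinity. By the Herglotz representation,
\be
\int_\R\IM m(\tau-i\kappa)\,\d\tau=\pi\|v\|_{-1}^2\qquad(\kappa>0)~.
\ee
For real $\tau\ge0$, the operator $B+\tau=K^{-1/2}(A_\tau-\zeta)K^{-1/2}$ is invertible, and $\IM m(\tau)=y\|(A_\tau-\zeta)^{-1}v\|^2$. Fatou's lemma now gives
\be\label{avz}
\int_0^\infty\|(A_\tau-\zeta)^{-1}v\|^2\,\d\tau\le\frac\pi y\,\|v\|_{-1}^2~.
\ee

Extend $T$ by zero beyond $t$, and let $u_\tau(t_1)=\int_0^{t_1}e^{-i(t_1-t')A_\tau}T(t')\,\d t'$. The Laplace transform $\int_0^\infty e^{i\zeta t_1}u_\tau(t_1)\,\d t_1$ equals $-i(A_\tau-\zeta)^{-1}\hat T(\zeta)$, where $\hat T$ is the Laplace transform of $T$. We apply (\ref{avz}) for each $E$, and use Plancherel's formula on both sides:
\be
\int_0^\infty\d\tau\int_0^\infty e^{-2yt_1}\|u_\tau(t_1)\|^2\,\d t_1\le\frac\pi y\int_0^t\|T(t')\|_{-1}^2\,\d t'~.
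\ee
The norm of $u_\tau(t_1)$ is constant for $t_1\ge t$. So the inner integral on the left is at least $e^{-2yt}\|u_\tau(t)\|^2/(2y)$. Letting $y\to0$ gives (\ref{avt}). \hfill$\square$

\subsection*{Proof of Theorem~\ref{th}}
By complex conjugation, it is enough to consider $t\ge0$. Fix $g_0\in{\cal G}$, and let $\tilde H$, $G$ and ${\cal J}$ refer to $g_0$. For $0\le\tau\le w$,
\be\label{scale}
A_\tau=H_{g_0}+\tau K=(1+\tau)H_g+\tau~,\qquad g=\frac{g_0}{1+\tau}~.
\ee

\emph{1. A fixed time.} Let $\psi\in H^2$, $\psi(t)=e^{-it\tilde H}\psi$ and $\Psi(t)={\cal J}\psi(t)$. With $T(t)=(H_{g_0}{\cal J}-{\cal J}\tilde H)\psi(t)$, Duhamel's formula reads
\be
\Psi(t)-e^{-itA_\tau}\Psi(0)=i\int_0^te^{-i(t-t')A_\tau}\bigl[T(t')+\tau K\Psi(t')\bigr]\,\d t'~.
\ee
The norm $\|G\psi(t)\|$ is constant. By Lemma~\ref{l3}, $\|T\|_{-1}\lesssim w\|G\psi\|$ and $\|K\Psi\|_{-1}\lesssim\|G\psi\|$. We apply Lemma~\ref{l4} to $T$ and to $K\Psi$ separately, use $\tau\le w$, and remove ${\cal J}$ by means of (\ref{J1}). For the distance $d_\tau(t)=\|e^{-itA_\tau}\psi-\psi(t)\|$ we obtain
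\be\label{dt}
\frac1w\int_0^wd_\tau(t)^2\,\d\tau\lesssim w\,\|G\psi\|^2\qquad(0\le t\le2\Lambda)~.
\ee

\emph{2. All times.} For $t'\ge0$, unitarity gives $d_\tau(t)\le d_\tau(t')+d_\tau(t+t')+2t'\|\tilde H\psi\|$. Squaring and averaging over $0\le t'\le w^{1/3}$, we find
\be
\sup_{t\le\Lambda}d_\tau(t)^2\le6\,w^{-1/3}\int_0^{2\Lambda}d_\tau(t)^2\,\d t+12\,w^{2/3}\|\tilde H\psi\|^2~.
\ee
By (\ref{dt}), the mean of this quantity over $\tau$ is $\lesssim w^{2/3}\|G\psi\|^2$.

From (\ref{scale}), $e^{-itH_g}=e^{i\tau t_1}e^{-it_1A_\tau}$ with $t_1=t/(1+\tau)$. Also $\|e^{i\tau t_1}\psi(t_1)-\psi(t)\|\lesssim w\|G\psi\|$ for $t\le\Lambda$. Therefore
\be\label{sup}
\frac1w\int_0^w\sup_{t\le\Lambda}\bigl\|e^{-itH_g}\psi-e^{-it\tilde H}\psi\bigr\|^2\,\d\tau\lesssim w^{2/3}\|G\psi\|^2~.
\ee

\emph{3. The initial state.} By (\ref{equiv}), $\langle\psi_0,G\psi_0\rangle\lesssim1$. We choose $\psi={\bf 1}(G\le w^{-1/3})\,\psi_0$. Then
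\be\label{cut}
\|\psi-\psi_0\|^2\lesssim w^{1/3}~,\qquad\|G\psi\|^2\lesssim w^{-1/3}~.
\ee
Hence (\ref{sup}) holds with $\psi_0$ in place of $\psi$, and with $w^{1/3}$ on the right.

\emph{4. The scattering length.} Suppose that $g=g_0/(1+\tau)$ also lies in ${\cal G}$. The segment from $g$ to $g_0$ stays at a distance at least $L^{-2}/2$ from $Z$. So $|\ln a(g)-\ln a(g_0)|\lesssim w$, and by (\ref{gamma}) the two values of $\gamma$ differ by $\lesssim w$.

Both $e^{-it\tilde H_g}\psi_0$ and $e^{-it\tilde H}\psi_0$ have $H^1$ norms $\lesssim1$, by (\ref{equiv}). According to (\ref{log}), the time derivative of their scalar product is then $\lesssim w$. Their squared distance is thus $\lesssim w$ for $t\le\Lambda$. Let $I(g_0)$ be the interval between $g_0/(1+w)$ and $g_0$. Its length $|I(g_0)|$ is comparable to $|g_0|w$, and we have proved that
\be\label{window}
\int_{I(g_0)\cap{\cal G}}e(g)^2\,\d g\lesssim w^{1/3}\,|I(g_0)|~.
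\ee

\emph{5. Conclusion.} The set ${\cal G}$ is compact and does not contain $0$. We cover it by intervals $I(g_0)$ with disjoint interiors. To do so, take for $g_0$ a remaining point of largest modulus, remove $I(g_0)$ except for its inner endpoint, and repeat. The total length of these intervals is at most $2M$. Summing (\ref{window}) gives
\be
\int_{\cal G}e(g)^2\,\d g\le\Lambda^Cw^{1/3}=\eps^{\sqrt{\sigma/6}/48-C\sigma}~.
\ee
Since $C$ is an absolute constant, the exponent exceeds $3\sigma$ when $\sigma$ is small enough. This proves (\ref{main}).

\emph{6. Repulsive potentials.} Let $V\ge0$, $W\ge0$ and $g=g_0>0$. Then $H_g\ge H_0$. By (\ref{log}) and (\ref{hardy}), $\langle\xi,H_g\xi\rangle\lesssim\|\xi\|_{H^1}^2$. So $\xi(t)=e^{-itH_g}\Psi(0)$ satisfies $\|\xi(t)\|_{H^1}\lesssim\|G\psi\|$, and
\be
\Bigl|\frac{\d}{\d t}\langle\xi(t),\Psi(t)\rangle\Bigr|=|\langle\xi(t),T(t)\rangle|\lesssim w\,\|G\psi\|^2~.
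\ee
By (\ref{J1}), $\|\Psi(t)\|^2$ varies by $\lesssim b\|G\psi\|^2$. It follows that $\|\xi(t)-\Psi(t)\|^2\lesssim w\|G\psi\|^2$ for $t\le\Lambda$. Using (\ref{J1}) and (\ref{cut}), we get $e(g)^2\lesssim w^{1/3}$ with no average. \hfill$\square$

\section{Three applications}\label{se:app}
In the first two applications, $V'$ is any bounded, central, non-negative potential of finite range whose scattering length is $a(g)$. Such a potential exists, by dilation. We denote by $H'$ the Hamiltonian (\ref{H}) with pair potential $V'$, unit coupling and no three-body force. The last part of Theorem~\ref{th} compares $H'$ with the \emph{same} operator $\tilde H_g$ as $H_g$.

\subsection*{The scattering amplitude for $N$ particles}
Take the potentials with unit range. Let $\Omega^\pm$ be the strong limits of $e^{itH_g}e^{-itH_0}$ as $t\to\pm\infty$. The operator $S_g=(\Omega^+)^*\Omega^-$ describes the scattering of $N$ free particles into $N$ free particles. Let $S'$ be the corresponding operator for $V'$.

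Let $\varphi$ and $\varphi'$ be wave packets whose Fourier transforms are smooth, with compact support in the region where the $N$ momenta are all different. Their low-energy versions are $\varphi_k(x)=k^N\varphi(kx)$ and $\varphi'_k(x)=k^N\varphi'(kx)$.

\begin{corollary}\label{c1}
Fix $N$, $\varphi$ and $\varphi'$. For almost every $g$,
\be\label{S}
\langle\varphi'_k,\,S_g\,\varphi_k\rangle=\langle\varphi'_k,\,S'\varphi_k\rangle+O(k^{\sigma/2})\qquad\text{as}\quad k\to0~.
\ee
\end{corollary}

The effect of the interaction is itself of order $1/\ln k$, as (\ref{cot}) shows. Equation (\ref{S}) says that, for any $N$, all orders in $1/\ln k$ are determined by the two-body scattering length.

\medskip
\noindent\emph{Proof.} We rescale with $\eps=k$, and put $t_0=\eps^{-\sigma}/2$. By non-stationary phase, there is a $c>0$ such that the part of $e^{-itH_0}\varphi$ in the region $|x_\alpha|\le c|t|$ has norm $O(|t|^{-n})$ for every $n$. The same holds for $\varphi'$. Cook's method therefore allows us to replace the limits $t\to\pm\infty$ by $t=\pm t_0$, with an error at most
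\be
C_n\int_{t_0}^\infty\bigl(\eps^{\nu-2}t^{-\nu}+\eps^{-2}t^{-n}\bigr)\,\d t=O(\eps^\sigma)
\ee
for large $n$. Up to this error, the left-hand side of (\ref{S}) equals
\be
\bigl\langle e^{-it_0H_0}\varphi',\;e^{-2it_0H_g}\,e^{it_0H_0}\varphi\bigr\rangle~,
\ee
and similarly for $S'$.

We apply case (i) of Theorem~\ref{th} to the normalized state proportional to $e^{it_0H_0}\varphi$, with $\eps=k_n=n^{-2/\sigma}$. The exceptional sets have summable measures. By the Borel--Cantelli lemma, (\ref{S}) holds along this sequence for almost every $g$.

Since $S_g$ and $S'$ are contractions, both matrix elements are Lipschitz functions of $\ln k$. As $\ln(k_n/k_{n+1})=O(k_n^{\sigma/2})$, the estimate extends to all small $k$. \hfill$\square$

\medskip
The words ``almost every'' cannot be removed, even for $N=2$. Suppose that a central potential of finite range has a zero-energy P-wave resonance. The P-wave phase-shift is then of order $1/\ln k$ \cite{BGD}, whereas it is $O(k^2)$ for $V'$.

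\subsection*{The dilute Bose gas}
In 2D, the Gross--Pitaevskii regime corresponds to a range $\eps=e^{-N}$. This is well within case (i).

\begin{corollary}\label{c2}
Let $V$ and $W$ satisfy {\rm(\ref{decay})} and be invariant under permutations of the particles. Let $\eps=e^{-N}$, and let $u_0$ be a normalized Schwartz function on $\R^2$. For almost every $g$, and for all $t>0$, the one-particle density matrix of $e^{-itH_g}u_0^{\otimes N}$ converges in trace norm to $|u_t\rangle\langle u_t|$ as $N\to\infty$, where
\be\label{GP}
i\,\partial_tu_t=-\tfrac12\Delta u_t+2\pi|u_t|^2u_t~.
\ee
\end{corollary}

The nonlinearity is repulsive even when $gV\le0$ everywhere. This is the many-body form of the universal sign of the phase-shift in (\ref{cot}).

\medskip
\noindent\emph{Proof.} By Theorem~\ref{th} and the Borel--Cantelli lemma, for almost every $g$,
\be\label{close}
\bigl\|e^{-itH_g}u_0^{\otimes N}-e^{-itH'}u_0^{\otimes N}\bigr\|\to0\qquad\text{for all }t~.
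\ee
For $H'$ we use the main theorem of Ref.~\cite{JLP}, which in our units reads as follows. Let $\Phi_N\in H^2$ be symmetric and normalized. Suppose that its one-particle density matrix tends to $|u_0\rangle\langle u_0|$, and that
\be\label{energy}
\frac1N\langle\Phi_N,H'\Phi_N\rangle\to\frac12\int|\nabla u_0|^2+\pi\int|u_0|^4~.
\ee
Suppose also that $u_t\in H^3$, which is true here because (\ref{GP}) is defocusing. Then the one-particle density matrix of $e^{-itH'}\Phi_N$ tends to $|u_t\rangle\langle u_t|$.

It remains to find such a $\Phi_N$ close in norm to $u_0^{\otimes N}$. Let $R=N^{-3}$. For $r\le R$, let $f$ be the zero-energy solution for $V'_\eps$ normalized by $f(R)=1$, and put $f=1$ for $r\ge R$. Then $0\le f\le1$, and
\be
\int\bigl(|\nabla f|^2+V'_\eps f^2\bigr)=\frac{2\pi}{\ln(R/\eps a)}=\frac{2\pi}N\,[1+o(1)]~,\qquad\int|\nabla f|\le CR~.
\ee
Take $\Phi_N=u_0^{\otimes N}\prod_\alpha f(x_\alpha)$. Omitting factors $f^2$ in an expectation value causes an error bounded by inserting $\sum_\beta{\bf 1}(|x_\beta|\le R)$, the sum being over the omitted pairs. In particular, $\|\Phi_N-u_0^{\otimes N}\|^2=O(N^2R^2)$.

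In the energy, the terms $|\nabla u_0|^2$ give $\frac N2\|\nabla u_0\|^2+o(N)$. Each pair gives $\frac{2\pi}N[\int|u_0|^4+o(1)]$. The terms $\nabla f\cdot\nabla u_0$ and $\nabla f(x_\alpha)\cdot\nabla f(x_\beta)$ add up to $O(N^2R+N^3R^2)$. So (\ref{energy}) holds.

Finally, we approximate $\Phi_N$ in $H^1$ by a symmetric function in $H^2$, and normalize it. The claim follows from (\ref{close}). \hfill$\square$

\subsection*{Large scattering length}
Let $g_c\in Z$ be a pole of $\ln a(g)$, approached from a side on which $a(g)\to\infty$. Apart from $g_c=0$, this happens when a new S-wave bound state is about to reach the threshold, however many deeper states are present. For $a_0>0$ and large $n$, define $g_n$ near $g_c$, on this side, by $a(g_n)=2^na_0$. Let $H^{(n)}$ be the Hamiltonian (\ref{H}) with $g=g_n$ and $\eps=2^{-n}$. Let $H^{\rm zr}(a_0)$ be the $N$-body zero-range Hamiltonian of Ref.~\cite{DFT} with scattering length $a_0$.

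\begin{corollary}\label{c3}
For almost every $a_0>0$, and for every $N$, the operators $e^{-itH^{(n)}}$ converge strongly to $e^{-itH^{\rm zr}(a_0)}$, uniformly on bounded time intervals.
\end{corollary}

\noindent\emph{Proof.} Restrict $a_0$ to a compact interval of $(0,\infty)$. Near the pole, $\ln a\sim c\,|g-g_c|^{-p}$ with $c>0$ and $p\ge1$. Hence $|g_n-g_c|\ge L^{-2}$ for large $n$, and $|\d\ln a/\d g|\le CL^2$ at $g_n$. We are in case (ii).

For a given $\psi_0\in H^1$, the exceptional values of $a_0$ form a set of measure $O(L^2\eps^\sigma)$, which is summable in $n$. We apply the Borel--Cantelli lemma to a countable dense set of states $\psi_0$, for each $N$. For almost every $a_0$, this shows that $e^{-itH^{(n)}}-e^{-it\tilde H_{g_n}}\to0$ strongly, uniformly on bounded time intervals.

By (\ref{gamma}), the wells $U$ have radius $\ell\to0$ and strength given by $1/|\gamma|=\ln(a_0/\ell)+\frac14+o(1)$. For this scaling, Griesemer and Hofacker \cite{GH} proved that the $N$-body Hamiltonians converge to $H^{\rm zr}(a_0)$ in the norm resolvent sense. The unitary groups then converge as claimed. \hfill$\square$

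\medskip
Every bound state of the zero-range model thus gives a state of the true system whose lifetime, in units of $a^2$, tends to infinity. This applies to the trimers of Bruch and Tjon \cite{BT}. It also applies, for each fixed $N$, to the droplets of Hammer and Son \cite{HS}, whose exponential binding law was recently proved by Frank and Seiringer \cite{FS}.

\section{Outlook}
We have shown that in 2D the two-body scattering length governs the low-energy dynamics of any number of particles. The shape of the potential, its deep bound states and the three-body forces change the wave function only by a power of $\eps$. The price is the exclusion of a small set of couplings.

It would be of interest to describe this set. For fixed $N$ and a fixed potential, we expect it to consist of the couplings at which some subsystem has a zero-energy resonance. We have not proved this, and our value of $\sigma$ is certainly far from the best one.

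The result does not cover 3D. In the resonant case it would be false there, because of the Efimov effect \cite{Efimov}. For a fixed potential, however, the analogue of Corollary~\ref{c2} is plausible. Lemma~\ref{l4} holds in any dimension, but the 3D Gross--Pitaevskii regime has $\eps=1/N$, and one can no longer afford to lose powers of $N$ as we did.

\appendix
\section{Existence of the scattering length}\label{app:a}
Let ${\cal B}$ be the space of continuous functions on $\R^2$ with finite norm $\sup(1+|x|)^{-\eta}|f(x)|$. Define
\be
{\cal K}f(x)=\frac1{2\pi}\int\ln|x-y|\;V(y)f(y)\,\d y~.
\ee
Since $|Vf|\le C\|f\|_{\cal B}(1+|y|)^{-2-2\eta}$, the function ${\cal K}f$ has a bounded gradient, and $\Delta{\cal K}f=Vf$. Put $k_f={\cal K}f-(2\pi)^{-1}\ln|x|\int Vf$. Treating separately the regions $|y|<|x|/2$ and $|y|\ge|x|/2$, one finds
\be\label{kf}
|k_f|+|x|\,|\nabla k_f|\le C\|f\|_{\cal B}\,|x|^{-\eta}\qquad(|x|\ge1)~.
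\ee
In particular ${\cal K}$ is compact on ${\cal B}$, by the Arzel\`a--Ascoli theorem. By the analytic Fredholm theorem, the quantities
\be
\varphi_g=(1-g{\cal K})^{-1}1~,\qquad B(g)=\frac g{2\pi}\int V\varphi_g
\ee
are meromorphic in $g$.

The function $B$ does not vanish identically. This is clear if $\int V\ne0$. If $\int V=0$, the coefficient of $g^2$ is $-(2\pi)^{-1}\int|\nabla{\cal K}1|^2<0$.

We set $f_g=\varphi_g/B(g)$ and $\ln a(g)=-1/B(g)$, and we let $Z$ be the set of real poles of $f_g$. It contains $0$, because $B(0)=0$. We have
\be
f_g=-\ln a+g{\cal K}f_g~,\qquad g\int Vf_g=2\pi~.
\ee
So $\ln a$ is regular outside $Z$, and (\ref{fg}) follows from (\ref{kf}) with $D(g)\le C(1+|g|)\|f_g\|_{\cal B}$. The bounds near $Z$ hold because the poles have finite order.

Finally, let $V\ge0$, and suppose that $f_g$ has a pole at some $g>0$. Its leading Laurent coefficient $f$ solves the zero-energy equation with $\int Vf=0$. By (\ref{kf}), $f$ is bounded and $\nabla f=O(|x|^{-1-\eta})$. Integration by parts gives $\int(|\nabla f|^2+gV|f|^2)=0$. Then $f=0$, which is a contradiction.

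\section{Lower bound for a shallow well}\label{app:b}
We prove (\ref{G}) in case (ii), following the argument of Ref.~\cite{DFT}. Let
\be
v(x)^2=2\ell^{-2}\,{\bf 1}(|x|<\ell)~,\qquad v_\alpha=v(x_\alpha)~,\qquad R_0=(H_0+\Lambda^4)^{-1}~.
\ee
It suffices to show that $(1-\sigma)(H_0+\Lambda^4)\ge|\gamma|\sum_\alpha v_\alpha^2$. By the Birman--Schwinger principle, this holds if the operator matrix $(v_\alpha R_0v_\beta)$ has norm at most $(1-\sigma)/|\gamma|$.

For the diagonal elements we use $R_0\le(-\Delta_{x_\alpha}+\Lambda^4)^{-1}$. The kernel of the latter operator is $K_0(\Lambda^2|x-y|)/2\pi$, where $K_0$ is the modified Bessel function. For $|x|,|y|<\ell$,
\be
0<K_0(\Lambda^2|x-y|)\le\ln\frac1{\ell\Lambda^2}+\Bigl|\ln\frac{|x-y|}\ell\Bigr|+C~.
\ee
Since $\int v^2=2\pi$, we get $\|v_\alpha R_0v_\alpha\|\le(\frac12-2\sigma)L+C$.

For $\alpha\ne\beta$, we use $x_\alpha$, $x_\beta$ and complementary orthogonal coordinates, with conjugate momenta $p$, $p'$ and $P$. The symbol of $H_0$ is at least $(p^2+p'^2)/2$. By the Schwarz inequality in $x_\alpha$, the Fourier transform of $v_\alpha u$ is bounded by a function $A(p',P)$ with $\|A\|\le C\|u\|$. In the same way, that of $v_\beta u'$ is bounded by a function $A'(p,P)$ with $\|A'\|\le C\|u'\|$. Hence
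\be
|\langle u,v_\alpha R_0v_\beta u'\rangle|\le C\int\frac{A(p',P)\,A'(p,P)}{p^2+p'^2}\,\d p\,\d p'\,\d P\le C\|u\|\,\|u'\|~.
\ee
The last step is Schur's test, with $\int|p'|^{-1}(p^2+p'^2)^{-1}\,\d p'=\pi^2/|p|$.

The norm of the matrix is therefore at most $(\frac12-2\sigma)L+CN^2$. On the other hand, Eq.~(\ref{gamma}) and the condition $\eps a\ge\eps^\sigma$ give
\be
\frac{1-\sigma}{|\gamma|}\ge(1-\sigma)\left(\tfrac12-\sigma\right)L\ge\left(\tfrac12-\tfrac32\sigma\right)L~.
\ee
Since $N\le M$, this is the larger of the two numbers when $\eps$ is small.

\end{document}
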